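# The regular polygon minimizes the first Robin eigenvalue

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ and every positive Robin parameter, we prove that the regular $n$-gon is the unique minimizer of the first Robin eigenvalue among simple polygons of given area with at most $n$ sides. The problem was open even for triangles. The Pólya–Szegő inequality for the principal frequency of polygons is a limiting case, and we obtain a proof of it that uses no numerical estimates.

## 1. Introduction

For a bounded Lipschitz domain $\Omega\subset\mathbb R^2$ and $\beta>0$, the first Robin eigenvalue is
$$\lambda_\beta(\Omega)=\min_{0\ne v\in H^1(\Omega)}\frac{\int_\Omega|\nabla v|^2+\beta\int_{\partial\Omega}v^2}{\int_\Omega v^2}.$$

**Theorem 1.** *Let $n\ge3$ and $\beta>0$. Let $P$ be a simple polygon, not necessarily convex, with at most $n$ sides, and let $P_n^*$ be the regular $n$-gon of the same area. Then*
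$$\lambda_\beta(P)\ge\lambda_\beta(P_n^*),$$
*with equality only if $P$ is congruent to $P_n^*$.*

As $\beta\to0$, this inequality yields the isoperimetric inequality for polygons. As $\beta\to\infty$, it yields the polygonal Faber–Krahn inequality.

### Previous results

Pólya and Szegő [PS] asked whether the regular $n$-gon is extremal, at fixed area, for the basic functionals of mathematical physics. Solynin and Zalgaller [SZ] proved this for logarithmic capacity, and singled out torsional rigidity and principal frequency as open. Those two Dirichlet problems were settled in November 2026: both by Wang [W], torsion by Bogosel, Bucur and Fragalà [BBF], and the eigenvalue by Li [Li].

For the Robin eigenvalue, Bossel [Bo] and Daners [D] proved that the ball is optimal among all domains. The polygonal problem has, to our knowledge, remained open for every $n$. This includes $n=3$ and $n=4$, since Steiner symmetrization does not apply; see [LS], [KW, §13] and [CL]. The closest known results are these.

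- The square is optimal among rectangles; see [KW].
- Optimizers exist in a class of generalized polygons (Carbotti, Cito and Pallara [CCP]).
- The eigenvalue $\lambda_\beta(P_n^*)$ decreases with $n$ (Chen and Cheng [CC]).
- For Robin *torsion*, the regular polygon is optimal among polygons circumscribed about a circle (Gui, Hu, Li and Yang [GHLY]).

### Method

We cut the polygon into cells, compare each cell with a triangle, and use convexity in the apex angle. This scheme goes back to Solynin's work (see [SZ]) and is used in [BBF, W, Li].

Two steps of the Dirichlet proofs do not carry over. The rearrangements that make a triangle isosceles do not control the Robin term. Also, the angular convexity is proved in [W, Li] by explicit numerical estimates for a single function, whereas here there is a different function for each $\beta$.

Our main new ingredient is an identity, (5.7), which writes the second derivative in the angle as a sum of three terms. The maximum principle gives the sign of each. The comparison with isosceles triangles then follows from this convexity and a one-dimensional estimate.

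We also use a convolution formula for Schwarz–Christoffel maps due to Li [Li], whose first step appears in [W]. Its short proof is included.

## 2. Cells and critical triangles

Since $\lambda_\beta(t\Omega)=t^{-2}\lambda_{t\beta}(\Omega)$, it suffices to prove Theorem 1 for every $\beta>0$ under the assumption $\lambda_\beta(P)=1$. From now on $\beta$ is fixed.

A **cell** is a convex polygon $Q$ with one distinguished side, its **base**. Its **opening** $\alpha$ is $\pi$ minus the sum of the two base angles. Let $\lambda(Q)$ be the first eigenvalue with the Robin condition on the base and the Neumann condition elsewhere.

By the Rayleigh quotient, $\lambda(tQ)$ decreases continuously and strictly from $\infty$ to $0$ as $t$ increases. The same holds for $\lambda_\beta(tP)$. Call $Q$ **critical** if $\lambda(Q)=1$. Every cell has exactly one critical size.

For $-\pi/2<\theta_1<\theta_2<\pi/2$, consider the triangle
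$$T=\{(x,y):0<x<h,\ x\tan\theta_1<y<x\tan\theta_2\},\tag{2.1}$$
with base on $x=h$ and apex $O=(0,0)$. We call its other two sides **legs**. Choose $h$ so that $T$ is critical, and let $\mathcal A(\theta_1,\theta_2)$ be its area. The area of the critical right triangle is
$$F(a)=\mathcal A(0,a),\qquad 0<a<\pi/2.$$
The constant test function gives $h\le2\beta$, so $F(0+)=0$.

We shall prove three statements.

**Proposition 2.** *If $0<\theta_1<\theta_2$, then $\mathcal A(\theta_1,\theta_2)>F(\theta_2-\theta_1)$.*

**Proposition 3.** *$F''>0$ on $(0,\pi/2)$.*

**Proposition 4.** *If a cell $Q$ has opening $\alpha>0$ and $\lambda(Q)\le1$, then $|Q|\ge2F(\alpha/2)$. Equality holds only for the critical triangle with equal base angles.*

## 3. The ground state of a triangle

Let $T$ in (2.1) be critical, and let $u$ be its positive ground state, with $\int_Tu^2=1$. Put
$$k=\beta/h,\qquad \mathbf x=(x,y),\qquad \ell=-\log u.$$
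On a side, $\nu$ denotes the outer unit normal and $\tau$ a unit tangent.

### 3.1. Regularity

The ground state of a Robin problem with bounded coefficient on a Lipschitz domain is continuous and strictly positive on the closure [AEG].

The function $v=e^{k|\mathbf x|^2/2}u$ satisfies the Neumann condition on all three sides, and
$$\Delta v=2k\,\mathbf x\cdot\nabla v+(2k-1-k^2|\mathbf x|^2)v.$$
We apply the standard regularity theory of the Neumann problem in polygons [G, Chs. 4 and 6], in which the first singular exponent at a corner of angle $\omega$ is $\pi/\omega$. It gives the following.

- The function $u$ is smooth up to the open sides and belongs to $H^2(T)\cap C^{1,\varepsilon}(\overline T)$ for some $\varepsilon>0$.
- At distance $r$ from a vertex, $|D^2u|=O(r^{\varepsilon-1})$.
- At an acute vertex, $u$ is $C^2$.

At a right angle between the base and a leg, $u$ is smooth by reflection. Thus $u\in C^2(\overline T)$ when $\theta_1=0$.

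Pull the problem back to a fixed triangle by affine maps. Since the eigenvalue is simple, $h$ and the pulled-back ground state depend smoothly on $(\theta_1,\theta_2)$, the latter with values in $H^1$. The dependence is also smooth in $H^2$. Indeed, on a convex polygon $(1-\Delta,\partial_\nu)$ is an isomorphism from $H^2$ onto $L^2\times\prod_{\text{sides}}H^{1/2}$ [G, Ch. 4], and its pullbacks form a smooth family.

### 3.2. Gradient bounds

We have
$$\Delta\ell=1+|\nabla\ell|^2,\qquad \ell_\nu=0\text{ on the legs},\qquad \ell_\nu=\beta\text{ on the base}.\tag{3.1}$$
In particular $\ell_{\nu\tau}=0$ on every side, and $\nabla\ell=k\mathbf x$ at every vertex.

Inequalities between vectors are understood componentwise. We write $Z^-=(\max(-Z_1,0),\max(-Z_2,0))$.

**Lemma 5.** *Let $\mathcal L=\Delta+\mathbf b\cdot\nabla$ with $\mathbf b$ bounded. Let $Z\in C(\overline T;\mathbb R^2)$ be smooth away from the vertices. Suppose that $\mathcal LZ\le0$ in $T$, that $Z^-\cdot\partial_\nu Z\ge0$ on the open sides, and that $Z\ge0$ at the vertices. Then $Z\ge0$.*

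*Proof.* The function $\psi=\frac12|Z^-|^2$ is locally $C^{1,1}$ away from the vertices, and vanishes at them. It satisfies $\mathcal L\psi\ge0$ almost everywhere and $\partial_\nu\psi\le0$. The strong maximum principle and Hopf's lemma exclude a positive maximum. ∎

The boundary hypothesis holds on any side with the following property:
$$Z\text{ is parallel to a fixed unit vector }\mathbf e\ge0,\quad\text{and}\quad \mathbf e\cdot\partial_\nu Z=0.\tag{3.2}$$
Indeed, $Z^-$ is then a multiple of $\mathbf e$.

**Lemma 6.** *If $\theta_1\ge0$, then $0\le\ell_x\le kx$ and $0\le\ell_y\le ky$ in $\overline T$.*

*Proof.* Take $\mathcal L=\Delta-2\nabla\ell\cdot\nabla$. Differentiating (3.1) gives $\mathcal L\nabla\ell=0$. Each side has a tangent $\tau\ge0$.

The field $Z=\nabla\ell$ satisfies (3.2) on the legs. On the base, $Z_1=\beta>0$ and $\partial_\nu Z_2=0$. Lemma 5 gives $\nabla\ell\ge0$.

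Now take $Z=k\mathbf x-\nabla\ell$. It vanishes at the vertices and satisfies (3.2) on all three sides. Also $\mathcal LZ=-2k\nabla\ell\le0$. Apply Lemma 5 again. ∎

### 3.3. First variation

For an affine function $V$ on a side $\Gamma$, put
$$I_\Gamma[V]=\int_\Gamma u^2(V\ell_{\nu\nu}-V_\tau\ell_\tau).$$
By (3.1), the integrand can be written as
$$u^2(V\ell_{\nu\nu}-V_\tau\ell_\tau)=V(1+\ell_\nu^2-\ell_\tau^2)u^2-(V\ell_\tau u^2)_\tau.\tag{3.3}$$

**Lemma 7.** *If the three sides move with affine outward normal velocities $V$, then $\lambda'=-\sum_\Gamma I_\Gamma[V]$.*

*Proof.* The motion is induced by an affine vector field $\xi$, with constant derivative $N$ and $V=\xi\cdot\nu$. Differentiate the pulled-back Rayleigh quotient and use $\int_T(|\nabla u|^2-u^2)=-\beta\int_{\rm base}u^2$. This gives
$$\lambda'=-2\int_T\nabla u\cdot N\nabla u-\beta\int_{\rm base}u^2\,\nu\cdot N\nu.$$
The tensor
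$$\Sigma=u^2D^2\ell=\nabla u\otimes\nabla u-uD^2u$$
is divergence free, and $\Sigma\nu=u^2\ell_{\nu\nu}\nu$ on each side. Two integrations by parts give
$$\int_{\partial T}u^2\ell_{\nu\nu}V=\int_T\Sigma:N=2\int_T\nabla u\cdot N\nabla u+\int_{\partial T}u^2(\ell_\tau V_\tau+\ell_\nu\,\nu\cdot N\nu).$$
Comparing the two formulas proves the lemma. ∎

Translations do not change $\lambda$, so $\sum_\Gamma I_\Gamma[1]\nu_\Gamma=0$. Hence $I_\Gamma[1]=\mu|\Gamma|$, with the same $\mu$ for all three sides. Dilation about $O$ gives
$$h\,I_{\rm base}[1]=2\int_T|\nabla u|^2+\beta\int_{\rm base}u^2,\tag{3.4}$$
so $\mu>0$.

For any motion of the sides, the derivative of the *critical* area is
$$\mathcal A'=\sum_\Gamma\Big(\int_\Gamma V-\mu^{-1}I_\Gamma[V]\Big).\tag{3.5}$$
To see this, note that adding a dilation to the motion changes neither side of (3.5). We may therefore assume $\lambda'=0$, and then (3.5) follows from Lemma 7.

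## 4. Obtuse triangles: proof of Proposition 2

It suffices to show that $(\partial_{\theta_1}+\partial_{\theta_2})\mathcal A>0$ when $\theta_1\ge0$.

Parametrize the base by arclength $t\in[0,L]$ from its lower end. Up to similarity, increasing both angles amounts to fixing the legs and moving the base with $V=t-L/2$. By (3.5), we must show that
$$\mathcal T:=I_{\rm base}[t-L/2]<0.$$

On the base write $U=u^2$ and $q=\ell_y$, and put $b=1+\beta^2$. Lemma 6 and the values of $\nabla\ell$ at the vertices give
$$0\le q(t)\le q(0)+kt,\qquad q(L)>0,\qquad U'=-2qU\le0.$$

*Case $k\ge b$.* By (3.3), the monotonicity of $U$, and (3.4),
$$I_{\rm base}[t]=\int_0^Lt(b-q^2)U-Lq(L)U(L)<\frac{Lb}2\int_0^LU\le\frac L2I_{\rm base}[1].$$
Thus $\mathcal T<0$.

*Case $k<b$.* By (3.3),
$$\mathcal T=\int_0^L\Big(t-\frac L2\Big)(b-q^2)U-\frac L2\big(q(0)U(0)+q(L)U(L)\big).$$
Integration by parts gives $\int_0^L(t-\frac L2)U=-\frac12\int_0^Lt(L-t)|U'|$. Moreover,
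$$\begin{aligned}\int_0^L\Big(\frac L2-t\Big)q^2U&\le\frac12\int_0^{L/2}\Big(\frac L2-t\Big)(q(0)+kt)|U'|\\&\le\frac L4q(0)U(0)+\frac k2\int_0^Lt(L-t)|U'|.\end{aligned}$$
Therefore $\mathcal T\le-\frac L2q(L)U(L)<0$. ∎

## 5. Convexity: proof of Proposition 3

Now let $\theta_1=0$ and $\theta_2=a$. The vertices are $O$, $B=(h,0)$ and $A=(h,w)$. Put $e=(\cos a,\sin a)$, and parametrize the hypotenuse $OA$ by $re$, $0\le r\le R$.

### 5.1. Signs of second derivatives

Lemma 6 gives
$$\ell_{xx}\ge k>0\ \text{ on }BA,\qquad 0\le\ell_{yy}\le k\ \text{ on }OB.\tag{5.1}$$

For a point $c=(c_1,c_2)$, define
$$G_c=(y-c_2)\ell_x-(x-c_1)\ell_y.$$
This is the derivative of $\ell$ along the clockwise rotation about $c$, so $\operatorname{div}(u^2\nabla G_c)=0$.

The function $G_O$ vanishes on both legs. On the base it equals $\beta y-h\ell_y\ge0$. Hence $G_O\ge0$ in $T$. Taking its normal derivatives on the legs, we get
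$$x\ell_{yy}-\ell_x\le0\ \text{ on }OB,\qquad r\ell_{\nu\nu}\ge\ell_r\ge0\ \text{ on }OA.\tag{5.2}$$

**Lemma 8.** *On the base, $\ell_{xx}\ge\ell_{yy}$. If $a\le\pi/4$, then $\ell_{yy}(h,y)$ is nondecreasing in $y$. If $a>\pi/4$, then $\ell_{xx}(h,y)$ is nondecreasing in $y$.*

*Proof.* Let $\epsilon=1$ if $a\le\pi/4$ and $\epsilon=-1$ otherwise. Put
$$Z=u^2(\ell_{xx}-\ell_{yy},\ 2\epsilon\ell_{xy}).$$
Applying $\partial_z^2$ to (3.1), with $z=x+iy$, gives $\operatorname{div}(\nabla\ell_{zz}-2\ell_{zz}\nabla\ell)=0$. Equivalently, $(\Delta+2\nabla\ell\cdot\nabla)Z=0$. We check the other hypotheses of Lemma 5.

*Legs.* The function $u$ extends evenly across each leg, so $u^2(\ell_{\tau\tau}-\ell_{\nu\nu})$ has zero normal derivative there. Also $\ell_{\nu\tau}=0$. Thus (3.2) holds with $\mathbf e=(1,0)$ on $OB$, and with $\mathbf e=(|\cos2a|,\sin2a)$ on $OA$.

*Base.* Here $Z_2=0$. Since $\operatorname{div}\Sigma=0$, we have $\partial_x(u^2\ell_{xx})=-\partial_y(u^2\ell_{xy})=0$. Since $\ell_x=\beta$, we have $\partial_x(u^2\ell_{yy})=-2\beta u^2\ell_{yy}$. Hence $\partial_xZ_1=2\beta u^2\ell_{yy}$. This is positive wherever $Z_1<0$, because $\Delta\ell>0$.

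*Vertices.* At $O$ and at $A$, the Hessian of $\ell$ has two eigenvectors forming an acute angle. It is therefore a multiple of the identity, and $Z=0$. At $B$ we have $Z\ge0$ by (5.1).

Thus $Z\ge0$, which proves the first assertion. Since $Z_2$ vanishes on the base, $\partial_xZ_2\le0$ there.

If $\epsilon=-1$, this says that $\ell_{xxy}\ge0$ on the base.

If $\epsilon=1$, it gives $\partial_y(u^2\ell_{yy})=-\partial_x(u^2\ell_{xy})\ge0$ on the base. Since $\ell_{yy}(B)\ge0$ and $u$ is nonincreasing in $y$, it follows that $\ell_{yy}$ is nondecreasing there. ∎

### 5.2. A stream function of one sign

Define $S_c\in C^1(\overline T)$ by
$$\partial_xS_c=-u^2\partial_yG_c,\qquad \partial_yS_c=u^2\partial_xG_c,\qquad S_c(O)=0.$$
Then $\operatorname{div}(u^{-2}\nabla S_c)=0$, and
$$\begin{aligned}\partial_xS_c&=u^2\big((x-c_1)\ell_{yy}-\ell_x\big)&&\text{on }OB,\\ \partial_yS_c&=u^2\big((y-c_2)\ell_{xx}-\ell_y\big)&&\text{on }BA,\\ \partial_rS_c&=u^2\big((r-c\cdot e)\ell_{\nu\nu}-\ell_r\big)&&\text{on }OA.\end{aligned}\tag{5.3}$$
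If $c$ lies on the line containing a leg, then $G_c=0$ on that leg, and so $\partial_\nu S_c=0$ there.

Put
$$K=I_{OA}[1]=\mu R,\qquad \rho=I_{OA}[r]/K.$$
By (5.2), $0\le\rho<R$. Rotating the hypotenuse about $O$ in (3.5) gives
$$F'(a)=\tfrac12R^2-R\rho.\tag{5.4}$$

**Lemma 9.** *The function $S=S_{\rho e}$ satisfies $S(O)=S(A)=0$ and $S\le0$ in $\overline T$.*

*Proof.* Write $c=\rho e$. The equality $S(A)=0$ is the definition of $\rho$. By (5.1)–(5.3), $S$ is nonincreasing along $OB$, so $S\le0$ there. On $OA$ we have $\partial_\nu S=0$.

Suppose that $\max S>0$. By the strong maximum principle and Hopf's lemma, the maximum is attained at a point $(h,y_0)$ with $0<y_0<w$, where $S_y=0$ and $S_x>0$.

If $a>\pi/4$, Lemma 8 shows that on the base
$$\partial_y\Big(y-c_2-\frac{\ell_y}{\ell_{xx}}\Big)=1-\frac{\ell_{yy}}{\ell_{xx}}+\frac{\ell_y\ell_{xxy}}{\ell_{xx}^2}\ge0.$$
So $S_y$ can change sign on the base only from negative to positive. Then $S(h,y_0)\le\max(S(B),S(A))=0$, a contradiction.

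If $a\le\pi/4$, Lemma 8 shows that
$$g(y)=G_c(h,y)=\beta(y-c_2)-(h-c_1)\ell_y(h,y)$$
is concave. We have $g(w)=0$, and $S_x>0$ means $g'(y_0)<0$. Hence $g(y_0)>0$. With $k_0=\beta/(h-c_1)$, these two inequalities say that at $(h,y_0)$
$$\ell_{yy}>k_0,\qquad k_0(y_0-c_2)>\ell_y\ge0.$$
Thus $(y_0-c_2)\ell_{xx}\ge(y_0-c_2)\ell_{yy}>\ell_y$. This gives $S_y>0$, again a contradiction. ∎

### 5.3. How the ground state varies

Now vary $a$, placing the critical triangles so that **the vertex $A$ and the line of the hypotenuse stay fixed**. Primes denote derivatives in $a$.

Let $\varphi=\partial_a\log u$, the derivative being taken at a fixed point of the plane. By §3.1, $\varphi\in H^1(T)$ and its trace on $OA$ belongs to $H^1(0,R)$. By local elliptic regularity, it is smooth up to the open sides.

**Lemma 10.** *We have $R'>0$, and $\varphi_r\le0$ on $OA$.*

*Proof.* The normal velocity is $y-w$ on $BA$ and $x-x_*$ on $OB$, where $x_*=-R'\sin a$. These are the normal components of the clockwise rotation about $c_*=(x_*,w)$.

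Since $\lambda'=0$, Lemma 7 and (5.3) give $S_{c_*}(A)=0$. Therefore
$$S_{c_*}(h,y)=\int_y^wu^2\big((w-t)\ell_{xx}+\ell_y\big)(h,t)\,dt>0\qquad(0\le y<w).\tag{5.5}$$
If $x_*\ge0$, then (5.1)–(5.3) would give $S_{c_*}(B)\le0$, contrary to (5.5). Hence $x_*<0$, that is, $R'>0$.

Next we show that $S_{c_*}\ge0$ on $OB$. On that side it coincides with $\widetilde S=S_{(x_*,0)}$, and $\partial_\nu\widetilde S=0$ there. On $OA$ we have $\widetilde S\ge0$ by (5.2) and (5.3). On the base, (5.3) and (5.5) give
$$\widetilde S(h,y)\ge S_{c_*}(B)-\int_0^w(u^2\ell_y)(h,t)\,dt\ge0.$$
The maximum principle and Hopf's lemma now give $\widetilde S\ge0$ in $\overline T$.

Differentiating the equation for $u$ gives $\operatorname{div}(u^2\nabla\varphi)=0$. Differentiating each boundary condition in (3.1), in a frame moving rigidly with its side, gives
$$\varphi_\nu=0\ \text{ on }OA,\qquad \varphi_\nu=\partial_\nu G_{c_*}\ \text{ on }OB\cup BA.$$
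Define $\Phi\in H^1(T)$ by $\Phi_x=-u^2\varphi_y$ and $\Phi_y=u^2\varphi_x$. Its trace is constant on $OA$, and we take this constant to be $0$. On each of the other sides, the trace differs from $S_{c_*}$ by a constant. These constants vanish, because a function in $H^{1/2}(\partial T)$ cannot jump.

Thus $\Phi\ge0$ on $\partial T$. Since $\operatorname{div}(u^{-2}\nabla\Phi)=0$, we get $\Phi\ge0$ in $T$. On $OA$, where $\Phi=0$, it follows that $u^2\varphi_r=\Phi_\nu\le0$. ∎

### 5.4. The second derivative

Put $\delta=R-\rho>0$ and $p=\ell_r(A)=\beta/\cos a$. Let $t=R-r$ be the distance from $A$, and set $V=r-\rho=\delta-t$. By (3.3), the identity $I_{OA}[V]=0$ reads
$$\int_0^R(\delta-t)(u^2-u_t^2)\,dt-\delta p\,u(A)^2=0.$$
Differentiate it in $a$ at fixed $t$. Since $\nabla u(O)=0$, we obtain
$$\delta'K-R'\rho\,u(O)^2-\delta p'u(A)^2+2\mathcal J=0.\tag{5.6}$$
Here $\mathcal J$ collects the terms containing $\partial_au=\varphi u$:
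$$\mathcal J=\int_0^RV\big(\varphi(1-\ell_r^2)+\varphi_r\ell_r\big)u^2\,dr-\delta p\,\varphi(A)u(A)^2.$$
Integrate by parts twice, using (3.3), (5.3) and $S(O)=S(A)=0$:
$$\mathcal J=\int_0^R\varphi\big(V(1-\ell_r^2)u^2-(V\ell_ru^2)_r\big)\,dr=\int_0^R\varphi S_r\,dr=-\int_0^RS\varphi_r\,dr.$$

By (5.4), $F'=R\delta-\frac12R^2$, so $F''=R\delta'-R'\rho$. Substituting (5.6) gives
$$F''=R'\rho\Big(\frac{R\,u(O)^2}{K}-1\Big)+\frac{R\,\delta\,p'\,u(A)^2}{K}+\frac{2R}{K}\int_0^RS\,\varphi_r\,dr.\tag{5.7}$$

By (3.3) and $\ell_r\ge0$, we have $K\le\int_0^Ru^2\le R\,u(O)^2$. Since $R'>0$ and $\rho\ge0$, the first term is nonnegative. The second is positive because $p'>0$. The third is nonnegative by Lemmas 9 and 10. Hence $F''>0$. ∎

## 6. Convex cells

**Lemma 11.** *Let $Q$ be a cell with positive opening and $\lambda(Q)\le1$, and suppose that $Q$ is not a triangle. Then the triangle $T$ with the same area and the same base angles has $\lambda(T)<1$.*

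*Proof.* Map the upper half-plane conformally onto $Q$, sending the negative axis to the base. Write $z=e^{t+i\theta}$. By the Schwarz–Christoffel formula, the area density in the coordinates $(t,\theta)$ is
$$J=C|z|^{2b}\prod_j|z-r_j|^{-2\gamma_j}.$$
Here $\pi b$ is one base angle, the $r_j>0$ correspond to the vertices off the base, and $\pi\gamma_j$ are the exterior angles at those vertices. We have $\gamma:=\sum\gamma_j=1-\alpha/\pi<1$. For $T$ the density is $J_0=C_0|z|^{2b}|z-1|^{-2\gamma}$.

Regard both densities as functions on the cylinder $\mathcal C=\mathbb R\times(\mathbb R/2\pi\mathbb Z)$. Following [Li, §2], we show that
$$J(t,\theta)=\int_{\mathcal C}J_0(t-t',\theta-\theta')\,d\sigma(t',\theta')\tag{6.1}$$
for an absolutely continuous probability measure $\sigma$.

The Dirichlet integral over the simplex $\{p_j>0,\ \sum p_j=1\}$ gives
$$\prod_j|z-r_j|^{-2\gamma_j}=\frac{\Gamma(\gamma)}{\prod_j\Gamma(\gamma_j)}\int\Big(\sum_jp_j|z-r_j|^2\Big)^{-\gamma}\prod_jp_j^{\gamma_j-1}\,dp.$$
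The inner sum has the form $|z-z_0|^2+d^2$. Here $d>0$, since there are at least two points $r_j$. Next,
$$(|z-z_0|^2+d^2)^{-\gamma}=\frac{1-\gamma}{\pi}\int_{\mathbb C}|z-\zeta|^{-2\gamma}\frac{d^{\,2-2\gamma}\,dA(\zeta)}{(|\zeta-z_0|^2+d^2)^{2-\gamma}}.$$
Indeed, for $z_0=0$ and $d=1$, this says that the spherical mean of the power $-2\gamma$ of the chordal distance from $z$ does not depend on $z$. The constant is found by setting $z=0$.

Finally, $|z|^{2b}|z-\zeta|^{-2\gamma}$ is a positive multiple of a translate of $J_0$ on $\mathcal C$. This proves (6.1). The measure $\sigma$ has mass one because $\int_{\mathcal C}J=\int_{\mathcal C}J_0=2|Q|$.

Pull back the ground state of $Q$ and extend it evenly to a bounded positive function $v$ on $\mathcal C$. Since $\lambda(Q)\le1$,
$$\int_{\mathcal C}|\nabla v|^2+2\beta\int_{\mathbb R}v(t,\pi)^2J(t,\pi)^{1/2}\,dt-\int_{\mathcal C}v^2J\le0.\tag{6.2}$$
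Let $v^*(t,\cdot)$ be the symmetric decreasing rearrangement of $v(t,\cdot)$ about $\theta=0$. Circular symmetrization does not increase the Dirichlet integral [PS, Ba], and $0<v^*(t,\pi)\le v(t,\pi)$.

The function $J_0(t,\cdot)$ is even and strictly decreasing on $(0,\pi)$. The Hardy–Littlewood inequality on each circle therefore gives
$$\int_{\mathcal C}v^2J_0(t-t',\theta-\theta')\,dt\,d\theta\le\int_{\mathcal C}(v^*)^2J_0(t-t',\theta)\,dt\,d\theta.$$
For the boundary weight, Jensen's inequality gives
$$J(t,\pi)^{1/2}\ge\int J_0(t-t',\pi-\theta')^{1/2}\,d\sigma>\int J_0(t-t',\pi)^{1/2}\,d\sigma.$$

Let $\mathcal E(t')$ be the left side of (6.2) with $J$ replaced by $J_0$ and $v$ by $v^*(\cdot+t',\cdot)$. The preceding inequalities show that $\int\mathcal E\,d\sigma<0$. So $\mathcal E(t')<0$ for some $t'$. The corresponding test function on $T$ gives $\lambda(T)<1$. ∎

**Proof of Proposition 4.** By Lemma 11, a cell with positive opening and $\lambda\le1$ has at least the area of the critical triangle with the same base angles. Equality holds only for that triangle. So we may assume that $Q$ is a critical triangle.

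If one base angle is at least $\pi/2$, Propositions 2 and 3, together with $F(0+)=0$, give
$$|Q|\ge F(\alpha)>2F(\alpha/2).$$

Otherwise, the base angles are $\pi/2-a_1$ and $\pi/2-a_2$, with $a_i>0$ and $a_1+a_2=\alpha$. A perpendicular to the base cuts $Q$ into cells $Q_1,Q_2$ of openings $a_1,a_2$, each with a right base angle. With $u$ the ground state of $Q$, put
$$\omega_i=\int_{Q_i}(|\nabla u|^2-u^2)+\beta\int_{\text{base of }Q_i}u^2.$$
Then $\omega_1+\omega_2=0$. When $Q_i$ is small, the boundary term dominates and $\omega_i>0$. Hence some perpendicular gives $\omega_1=\omega_2=0$.

For this cut, $\lambda(Q_i)\le1$, so $|Q_i|\ge F(a_i)$ by the first paragraph. Proposition 3 gives
$$|Q|\ge F(a_1)+F(a_2)\ge2F(\alpha/2),$$
with equality only if $a_1=a_2$. ∎

## 7. Cutting a simple polygon

Fix $n\ge3$ and put
$$s=F'(\pi/n),\qquad \kappa=\frac{2\pi}{n}s-2F(\pi/n).$$
Both numbers are positive, since $F$ is positive and strictly convex with $F(0+)=0$. Let $T_n$ be the critical isosceles triangle of opening $2\pi/n$.

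By Propositions 3 and 4, every cell with $\alpha>0$ and $\lambda(Q)\le1$ satisfies
$$|Q|\ge s\alpha-\kappa,\quad\text{with equality only for }T_n.\tag{7.1}$$

Let $P$ be a simple polygon with $\lambda_\beta(P)=1$, and let $u$ now denote its positive ground state. The partitions in [BBF, W, Li] balance angles against areas or masses. We instead balance the signed energy of $u$, in the spirit of Payne and Weinberger [PW].

A **piece** is a simple polygon $Q\subset P$ whose boundary is divided at two **corners** $E,E'$ into two arcs:

- a **Robin arc** contained in $\partial P$, made of $m\ge1$ maximal segments, whose $m-1$ junctions we call **inner vertices**;
- a **free arc**, along which every interior angle of $Q$ is at most $\pi$.

There is no restriction on the angles at the corners. The **opening** $\alpha\le\pi$ of the piece is $\pi$ minus the total turning of its free arc. For a cell, this agrees with the earlier definition. A piece with a straight free arc is a **pocket**, and has $\alpha=\pi$. Put
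$$\omega(Q)=\int_Q(|\nabla u|^2-u^2)+\beta\int_{\text{Robin arc}}u^2.$$

**Lemma 12.** *Every piece with $\omega(Q)\le0$ satisfies $|Q|\ge s\alpha-m\kappa$. If equality holds, then $Q$ is tiled by $m$ copies of $T_n$ whose bases are its Robin segments.*

*Proof.* For $\alpha\le0$ the inequality is trivial and strict. Assume $\alpha>0$ and use induction on $m$.

If $m=1$, the corner angles add up to $\pi-\alpha$. So $Q$ is a cell with $\lambda(Q)\le1$, and (7.1) applies.

Now let $m\ge2$, and let $[E,D]$ be the first Robin segment.

**Case 1: both corner angles are less than $\pi$.** All reflex vertices of $Q$ are then inner vertices.

We move a chord $[X,Z]$, with $X\in(E,D]$ and $Z$ on the free arc. It cuts off at $E$ a cell $C\subset Q$ with base $[E,X]$. Start with $X=D$ and $Z$ close to $E$, and rotate the chord about $D$ so that $Z$ advances along the free arc.

Whenever the relative interior of the chord touches $\partial Q$, it contains a reflex vertex, and hence an inner vertex. Continue rotating in the same sense about the inner vertex $U$ on the chord that is nearest to $Z$. This is possible as long as $Z\ne E'$: the open segment $(U,Z)$ lies in $Q$, and the segment $(X,U)$ moves into the convex region already cut off.

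The base angle of $C$ at $X$ increases, so the opening $\alpha_C$ decreases from its initial value $\pi-\angle E>0$. The pivot changes only finitely often, since at each change the chord passes through two vertices. While $\alpha_C\ge0$, the point $X$ cannot reach $E$. Otherwise the chord, which always contains an inner vertex, would collapse into the first free segment.

The number $\omega(C)$ varies continuously. Initially it is close to $\beta\int_{[E,D]}u^2>0$. Stop at the first moment when
$$\omega(C)=0,\qquad\text{or}\qquad\alpha_C=0,\qquad\text{or}\qquad Z=E'.$$

Each component of $Q\setminus\overline C$ is cut off by a subsegment of the chord. If $Z\ne E'$, the segment $[U,Z]$ cuts off a piece $Q'$ whose Robin arc runs from $U$ to $E'$. Splitting the angle at $Z$ adds $\pi$ to the total turning, so $Q'$ has opening $\alpha-\alpha_C$. All other components are pockets.

The Robin arc of every component has an endpoint at an inner vertex of $Q$. It therefore has at most $m-1$ segments.

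The number $\omega(Q)\le0$ is the sum of $\omega(C)\ge0$, the values of $\omega$ on these components, and the positive contributions of any Robin segments lying along the chord. So some component has $\omega\le0$.

If that component is a pocket, induction gives
$$|Q|>s\pi-(m-1)\kappa>s\alpha-m\kappa.$$

Otherwise it is $Q'$. Then $Z\ne E'$, so $\omega(C)=0$ or $\alpha_C=0$. In either case $|C|\ge s\alpha_C-\kappa$. By induction,
$$|Q|\ge|C|+|Q'|\ge(s\alpha_C-\kappa)+s(\alpha-\alpha_C)-(m-1)\kappa=s\alpha-m\kappa.$$
Equality forces $Q'$ to have $m-1$ Robin segments, so that $U=X=D$. It also forces $C$ to be a copy of $T_n$, and equality to hold for $Q'$. This gives the asserted tiling.

**Case 2: a corner angle, say at $E$, is at least $\pi$.** If it equals $\pi$, transfer $[E,D]$ to the free arc. This preserves $\alpha$ and decreases both $\omega$ and $m$, so induction gives strict inequality.

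If it exceeds $\pi$, prolong the first free segment beyond $E$ until it first meets $\partial Q$, at a point $Y$. The free arc turns by less than $\pi$, so $Y$ does not lie on it. The cut $[E,Y]$ divides $Q$ into two pieces:

- a pocket with at most $m$ Robin segments;
- a piece of opening $\alpha$ with at most $m-1$ Robin segments.

If the pocket has $m$ Robin segments, then $Y$ is interior to the last Robin segment of $Q$, and both corner angles of the pocket are less than $\pi$. Thus each of the two pieces is covered either by induction or by Case 1. One of them has $\omega\le0$, and its area alone is at least $s\alpha-m\kappa$. So the inequality for $Q$ is strict. ∎

**Proposition 13.** *Let $P$ be a simple polygon with $m$ sides and $\lambda_\beta(P)\le1$. Then*
$$|P|\ge2\pi s-m\kappa=2nF(\pi/n)+(n-m)\kappa.\tag{7.2}$$
*If equality holds, then $P$ is tiled by $m$ copies of $T_n$ whose bases are its sides.*

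*Proof.* After shrinking $P$, we may assume $\lambda_\beta(P)=1$.

Triangulate $P$ by diagonals. Each diagonal divides $P$ into two pockets whose values of $\omega$ add up to $0$. Orient the corresponding edge of the dual tree toward a pocket with $\omega\le0$.

A finite oriented tree has a sink. So there is a triangle $\Delta$ of the triangulation, with sides $e_1,e_2,e_3$, such that the pocket beyond $e_i$ has $\omega\ge0$ whenever $e_i$ is a diagonal.

For $z\in\overline\Delta$, let $Q_i(z)$ be the union of the triangle $\operatorname{conv}(e_i,z)$ and the pocket beyond $e_i$. If $e_i$ is a side of $P$, there is no such pocket, and the Robin arc of $Q_i(z)$ is $e_i$ itself. The functions $f_i(z)=\omega(Q_i(z))$ are continuous, and
$$f_1+f_2+f_3=0,\qquad f_i\ge0\ \text{ on }e_i.$$

Let $z_i$ be the barycentric coordinate that vanishes on $e_i$. By Brouwer's theorem, the map
$$z_i\mapsto\frac{z_i+f_i^+(z)}{1+\sum_jf_j^+(z)}$$
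has a fixed point. There $f_i^+=z_i\sum_jf_j^+$. If the last sum were positive, we would have $f_i>0$ whenever $z_i>0$, and $f_i\ge0$ otherwise. This contradicts $\sum f_i=0$. Hence every $f_i$ vanishes at the fixed point.

None of the three regions is then degenerate, since a degenerate one has $f_i>0$. They are pieces which tile $P$ and have $m$ Robin segments in total. Their openings add up to $2\pi$, or to more if $z$ is a vertex of $\Delta$. Apply Lemma 12 to each piece and add. ∎

**Proof of Theorem 1.** Assume $\lambda_\beta(P)=1$.

The regular $n$-gon built from $2n$ critical right triangles with apex angle $\pi/n$ has area $2nF(\pi/n)$. Reflecting the ground state of the triangle gives a positive Robin eigenfunction on this polygon, so its first eigenvalue is $1$.

Since $P$ has $m\le n$ sides, (7.2) gives $|P|\ge2nF(\pi/n)$. Monotonicity under dilation yields
$$\lambda_\beta(P_n^*)\le1=\lambda_\beta(P).$$

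If equality holds, then $m=n$ and equality holds in (7.2). So $P$ is tiled by $n$ copies of $T_n$ based on its sides. All its sides are equal, and each of its angles is at least $\pi-2\pi/n$. The angles add up to $(n-2)\pi$, so they are all equal, and $P$ is regular. ∎

## 8. Consequences

**Fixed perimeter.** The regular $n$-gon has the largest area among polygons of given perimeter with at most $n$ sides, and $\lambda_\beta$ decreases under dilation. So Theorem 1 also holds with perimeter in place of area.

**The Dirichlet limit.** On a Lipschitz domain, $\lambda_\beta$ tends to the first Dirichlet eigenvalue $\lambda_D$ as $\beta\to\infty$. Theorem 1 therefore gives $\lambda_D(P)\ge\lambda_D(P_n^*)$, the inequality of [W, Li]. The limit does not recover its equality case.

**A Robin honeycomb inequality.** *If a convex polygon $\Omega$ with at most six sides is tiled by convex polygons $P_1,\dots,P_N$, then for every $\beta>0$*
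$$\max_i\lambda_\beta(P_i)\ge\lambda_\beta(H),$$
*where $H$ is the regular hexagon of area $|\Omega|/N$.*

To prove this, rescale so that the maximum equals $1$. By Euler's formula, the tiles have at most six sides on average [FT]. Summing (7.2) with $n=6$ gives $|\Omega|/N\ge12F(\pi/6)$, which means $\lambda_\beta(H)\le1$.
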